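\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\B{\mathcal{B}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\err}{err}

\begin{document}
\title{Linearity testing at constant rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A function that passes the linearity test of Blum, Luby and Rubinfeld with probability slightly above $1/2$ is correlated with a linear function. Guarantees of this kind, known as soundness in the list-decoding regime, drive query-efficient PCPs. Here they come with the exponential length of the Hadamard code. Locally testable codes of constant rate are now known, but their analyses say nothing about words that pass only slightly more often than a random word.

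We construct explicit codes of constant rate that are testable in the list-decoding regime. For every $\eta>0$ we give codes over a constant alphabet, of distance $1-\eta$, with a $2$-query test that accepts each word with probability at most $\eta$ plus its agreement with the code. We also give binary codes of constant rate and distance $1/2-\eta$ with a $3$-query test of soundness arbitrarily close to $1/2$, and with tests of amortized query complexity arbitrarily close to $2$. All the tests have perfect completeness. The proof combines good locally testable codes with the direct product theorem for Kaufman--Oppenheim complexes.
\end{abstract}

\section{Introduction}

How short can a code be and still have tests as sound as linearity tests? A local test for a code $C$ reads a few random symbols of a word $f$, and should separate two cases:
\begin{enumerate}
\item $f$ is a codeword.
\item $f$ has almost no correlation with any codeword.
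\end{enumerate}
For the Hadamard code, whose codewords are the truth tables of linear functions, this is linearity testing. The BLR test \cite{BLR} is:
\begin{enumerate}
\item Pick two random inputs $x,y$.
\item Accept if $f(x)+f(y)=f(x+y)$.
\end{enumerate}
Bellare et al.\ \cite{BCH} proved that acceptance with probability $1/2+\epsilon$ forces correlation $2\epsilon$ with a linear function. So the test has soundness $s=1/2$ with $q=3$ queries, and its \emph{amortized query complexity} $q/\log_2(1/s)$ is $3$. Samorodnitsky and Trevisan \cite{ST00} brought this ratio down to $1+O(1/\sqrt q)$ with the Complete Graph Test. They proved that it is optimal among non-adaptive tests \cite{ST06}, and Lovett \cite{Lov} gave a direct proof that covers adaptive tests.

These works were motivated by PCPs, where the length of the encoding matters as well as the number of queries. The Hadamard code has exponential length. Low degree tests give soundness in the same regime, the \emph{list-decoding regime}, with polynomial length \cite{RS,AS}, and with almost linear length \cite{MR}.

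Goldreich and Sudan \cite{GS} asked for locally testable codes of linear length. These were constructed by Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and by Panteleev and Kalachev \cite{PK}. First and Kaufman \cite{FK} gave a $2$-query version. In these codes a word is shown to be near the code when it passes with probability close to $1$. Repeating the test lowers the acceptance probability, but multiplies the number of queries.

A separate line of work constructs direct product tests of linear size with arbitrarily small soundness error \cite{BLM,DDL,OS}. These test the encoding of an arbitrary string, and the resulting code has vanishing relative distance. Bafna, Minzer, Vyas and Yun \cite{BMVY} add constraints to them by routing, and obtain PCPs with a polylogarithmic overhead in length.

We show that constant rate, nearly optimal distance and soundness in the list-decoding regime can be had together, with two queries over a constant alphabet or three queries over $\F_2$. To our knowledge, no code of constant rate and distance was previously known to have such tests. The statements are Theorems~\ref{two}, \ref{three} and~\ref{many}.

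\subsection{Our techniques}
Let $X$ be a Kaufman--Oppenheim complex \cite{KO}, and let $G$ be its group of symmetries. We place a Tanner code on the edges of $X$, take its tensor square, and keep the $G$-invariant matrices. This is the product construction of \cite{DELLM,PK}, and it has length $O(|G|)$. It is important that $G$ has few orbits on edges. This makes the testability of the code independent of the degree of $X$.

The test compares the restriction of a codeword to a product of two vertex links with its restriction to a random sample of positions. Suppose that the two agree with small constant probability. We decode in three steps.

First, we apply the direct product theorem of O'Donnell and Singer \cite{OS} in each of the two directions, and glue the results into one assignment. It matches a constant fraction of the links, up to a small constant error.

Second, that error is too large for the testability of the code, so we reduce it. A symbol that is claimed by many links is determined by the symbols of its neighbors, and this lets us correct the assignment.

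Third, the corrected assignment need not be $G$-invariant. However, its translates fall into a bounded number of clusters, and $G$ has no proper subgroup of small index. So it is close to an invariant assignment, and hence to a codeword.

The binary codes are obtained by concatenating with Hadamard codes of constant length. The Fourier analysis there follows \cite{Has}, and the reuse of queries follows \cite{ST00}. Our gluing arguments are in the style of \cite{IKW}, and the parallel decoder of Section~\ref{basesec} is a variant of the decoders in \cite{DELLM,LZ}.

\section{Preliminaries}

\subsection{Codes and tests}
All codes are $\F_2$-linear, over an alphabet $\F_2^b$. A family of codes is \emph{good} if it is infinite, can be constructed in polynomial time, has a fixed alphabet, and has rate and relative distance bounded away from zero. A binary code is \emph{$\eta$-balanced} if every nonzero codeword has relative weight $1/2\pm\eta$. For a word $f$, the \emph{agreement} and, in the binary case, the \emph{correlation} are
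$$\agr(f,C)=\max_{c\in C}\P_i[f_i=c_i],\qquad \cor(f,C)=\max_{c\in C}\big|\E_i(-1)^{f_i+c_i}\big|.$$
The tests below are non-adaptive and accept every codeword with probability $1$.

\begin{thm}[main theorem]\label{two}
For every $\eta>0$ there is a good family of codes $C$ of relative distance at least $1-\eta$, with a $2$-query test such that for every word $f$,
$$\P[f\text{ is accepted}]\le \agr(f,C)+\eta .$$
\end{thm}

\begin{thm}\label{three}
For all $\epsilon,\eta>0$ there is a good family of $\eta$-balanced binary codes $C$, with a test that checks whether three bits sum to zero, such that
$$\P[f\text{ is accepted}]\ge \tfrac12+\epsilon\quad\Longrightarrow\quad \cor(f,C)\ge \epsilon^{3/2}/7 .$$
\end{thm}

\begin{thm}\label{many}
For every $\eta>0$ there is a good family of $\eta$-balanced binary codes $C$ that has, for every $m\ge1$, a test with $2m^2+2m$ queries such that for every word $f$,
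$$\P[f\text{ is accepted}]\le 2^{-m^2}+(1-2^{-m^2})\cor(f,C)+\eta .$$
\end{thm}

In Theorem~\ref{three} we may take $\eta$ much smaller than $\epsilon^3$. The Johnson bound then leaves only $O(\epsilon^{-3})$ codewords with the stated correlation. For $m=1$, Theorem~\ref{many} is the inequality of \cite{BCH}, with one more query and an additive error $\eta$. For large $m$ and small $\eta$, the amortized query complexity tends to $2$.

\begin{rem}
We do not reach the amortized query complexity $1+o(1)$ of the Complete Graph Test, and we do not know whether that is possible at constant rate. We make no attempt to optimize the dependence of the rate or the alphabet on $\eta$.
\end{rem}

\subsection{Two known results}
Two random variables $U,V$ are \emph{$\lambda$-independent} if
$$|\mathrm{Cov}(\varphi(U),\psi(V))|\le\lambda\sqrt{\mathrm{Var}\,\varphi(U)\ \mathrm{Var}\,\psi(V)}$$
for all real functions $\varphi,\psi$. In this case, if $|\psi|\le1$, then $\E[\psi(V)\mid U]$ is within $\lambda$ of $\E\psi(V)$ in $L^2$. We refer to this as \emph{sampling}. If $(U,V)$ and $(U',V')$ are independent pairs and each is $\lambda$-independent, then so are $(U,U')$ and $(V,V')$.

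In a \emph{$d$-partite complex}, every vertex has a type in $[d]$, and every \emph{chamber} consists of one vertex of each type. A \emph{$k$-face} is a set of $k$ vertices of a chamber. We write $\omega$ for a uniformly random chamber, and $\omega_I$ for its vertices with types in $I$. A random $k$-face is a random $k$-subset of $\omega$.

The \emph{direct product test} is applied to a collection of strings $F[A]\in\Sigma^A$, one for each $k$-face $A$. It picks $\omega$, a random set $B\subset\omega$ of size $\sqrt k$, and two independent $k$-faces with $B\subset A,A'\subset\omega$. It accepts if $F[A]$ and $F[A']$ agree on $B$.

\begin{thm}[\cite{KO,OS}]\label{hdx}
For every $\epsilon>0$ there is $\delta>0$ such that the following holds for all large enough squares $k$, then all large enough $d$, and then all large enough primes $p$. There is an infinite family of $d$-partite complexes $X$, constructible in polynomial time, each with an action of a finite group $G$, such that:
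\begin{enumerate}
\item[(a)] $G$ preserves types, is transitive on chambers, and is generated by elements of order $p$. The orders of the vertex stabilizers are bounded in terms of $d$ and $p$.
\item[(b)] For disjoint $I,J,L\subset[d]$, conditioned on any value of $\omega_L$, the variables $\omega_I$ and $\omega_J$ are $\lambda$-independent. Here $\lambda=\lambda(d,p)>0$ tends to $0$ as $p\to\infty$.
\item[(c)] For any alphabet $\Sigma$, if $F$ passes the direct product test with probability at least $\epsilon$, then there is a function $f$ on the vertices such that, with probability at least $\delta$, $F[A]$ and $f|_A$ differ in at most $\epsilon k$ places.
\end{enumerate}
\end{thm}

These are the coset complexes of Kaufman and Oppenheim. The group $G$ is generated by elementary matrices over a finite quotient of a polynomial ring of characteristic $p$. Part (a) and local spectral expansion are from \cite{KO}. Part (b) follows from the latter by the bound on colored walks in \cite{DD19}. Part (c) is the main theorem of \cite{OS}, which builds on \cite{BM,DD24,KOW}.

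\begin{lemma}[{\cite[Lemma 5.1]{DELLM}}]\label{local}
There are absolute constants $\delta_0,\kappa_0\in(0,1)$ and $d_0$ such that, for every large multiple $D$ of $d_0$, there is a code $C_0\subset\F_2^D$ of rate at least $7/8$ and relative distance at least $\delta_0$ with the following property. Let $w_1,w_2$ be $D\times D$ matrices that differ in a $\Delta$ fraction of entries, where the rows of $w_1$ and the columns of $w_2$ are in $C_0$. Then some $w\in C_0\otimes C_0$ differs from $w_1$ in at most a $\Delta/\kappa_0$ fraction of the rows, and from $w_2$ in at most a $\Delta/\kappa_0$ fraction of the columns.
\end{lemma}

We write $o(1)$ for a quantity that tends to $0$ as $p\to\infty$ with all other parameters fixed. It is always uniform in the size of $X$ and in the functions involved. We put $\gamma_0=\delta_0^2/8$.

\section{The codes}\label{codesec}

\subsection{Views}
Fix $r<d$ and put $n=d-r$. Vertices of the first $r$ types are \emph{centers}, and the other vertices are \emph{points}. Let $V$ be the set of points. A random chamber $\omega$ consists of its \emph{hub} $h$, the set of its $r$ centers, and of the set $\tau$ of its $n$ points. Let $o$ be a random element of $h$, and $x$ a random element of $\tau$. From a second, independent chamber define $h',\tau',o',y$ in the same way. We use the following objects:
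\begin{itemize}
\item the \emph{cell} $z=(x,y)$ and the \emph{grid} $\Gamma=\tau\times\tau'$;
\item the \emph{big view} $S=(o,o')$ and the pair of hubs $H=(h,h')$;
\item the \emph{small view} $u=(H,z_1,\dots,z_M)$, where the cells $z_i$ are drawn independently given $H$.
\end{itemize}
The cells \emph{of} $S$ are those that can occur given $S$, and similarly for $H$. The points of $o$ and of $h$ are defined in the same way. For two functions on cells, $\dist$ is the probability that they differ at $z$. We write $\dist_S$ and $\dist_H$ for this probability conditioned on $S$ or on $H$, and $\dist_o$ for the analogue on points. The measure of a set always refers to these distributions.

Theorem~\ref{hdx}(b) remains true when the types of the two variables are chosen independently at random, provided they are always disjoint. For example, $S$ and $z$ are $\lambda$-independent, and so are $H$ and $z$ given $S$. We need two more estimates, both obtained by expanding a square and applying (b) to the cross terms. For any function $\varphi$,
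\begin{equation}\label{hub}
\E\big(\E[\varphi(o)\mid h]\big)^2\le(\E\varphi)^2+\tfrac2r\,\E\varphi^2 ,
\end{equation}
and this also holds conditioned on any points of the chamber. In particular, $S$ and $u$ are $\sqrt{2/r}$-independent. Next, fix $o$ and a set of points of conditional measure $\mu$. If $A$ is a random $k$-subset of $\tau$, then
\begin{equation}\label{cheb}
\text{the fraction of $A$ in the set has mean $\mu$ and variance at most $2/k$.}
\end{equation}

\subsection{The base code}
An \emph{edge} is a pair of points in a common chamber. A random edge at $x$ is chosen by picking a random chamber through $x$ and another random point of it. By (b), the nontrivial eigenvalues of this random walk on $V$ have absolute value at most $\lambda_0=1/(n-1)+\lambda$.

We lift this weighted graph to a regular graph on which $G$ acts freely. Fix a chamber, let $x_i(g)$ be the vertex of type $i$ in its image under $g$, and let $G_i$ be the stabilizer of $x_i(1)$. For $i>r$, call $(g,i)$ a \emph{clone} of $x_i(g)$. For every $g\in G$, $r<i<j$, $a\in G_i$ and $b\in G_j$, join the clones $(ga,i)$ and $(gb,j)$ by $L/(|G_i||G_j|)$ \emph{wires}. These wires lie over the edge $\{x_i(g),x_j(g)\}$. Here $L$ is a large constant divisible by $d_0$ and by all the denominators.

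Each clone has $D=(n-1)L$ wires, and a random wire at a clone of $x$ lies over a random edge at $x$. The group acts freely on clones and on wires, so we can number the wires at each clone in a $G$-invariant way.

Let $E$ be the set of all wires, $E_e$ the set of those over the edge $e$, and $E_x$ the set of those at clones of $x$. Let $C_x\subset\F_2^{E_x}$ consist of the words that lie in $C_0$ at every clone of $x$. The \emph{base code} $\B$ consists of the matrices $c\in\F_2^{E\times E}$ such that
\begin{enumerate}
\item every row and every column restricts to a word of $C_x$, for every $x$;
\item $c(g\varepsilon,g\varepsilon')=c(\varepsilon,\varepsilon')$ for all $g\in G$ and $\varepsilon,\varepsilon'\in E$.
\end{enumerate}

The \emph{symbols} at the cell $z=(x,y)$ are the elements of $\Sigma_z=C_x\otimes C_y$. An \emph{assignment} $F$ gives a symbol to every cell, and $G$ acts on assignments by permuting the wires. We regard a codeword as an assignment by restricting it to each $E_x\times E_y$.

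For an edge $e=\{x,x_1\}$, the pair $(e,y)$ is \emph{violated} if $F(x,y)$ and $F(x_1,y)$ differ on $E_e\times E_y$. Violated pairs $(x,e')$ are defined symmetrically. Let $\viol(F)$ be the sum of the measures of these two sets of pairs. The codewords are exactly the invariant assignments with $\viol(F)=0$.

\begin{lemma}\label{base}
There is an absolute constant $\sigma>0$ such that, when $n$ and $p$ are large:
\begin{enumerate}
\item $\dim\B\ge|G|/2$, and every nonzero codeword is nonzero on a set of cells of measure at least $\delta_0^2/4$.
\item Every invariant assignment $F$ with $\viol(F)\le\sigma/(2n^2)$ is within distance $4\viol(F)/\delta_0$ of a codeword.
\end{enumerate}
\end{lemma}

\subsection{The main lemmas}
Let $\B_S$ be the space of restrictions of codewords to the cells of $S$. A \emph{table} $T$ chooses an element $T(S)\in\B_S$ for every $S$. A \emph{guess} $P$ gives, for every $u$, nonnegative weights $P_u(a)$ of total mass at most $1$ to the tuples $a$ of symbols on $u$. Define
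$$\val(S)=\E\big[P_u(T(S)|_u)\mid S\big].$$

\begin{lemma}[main lemma]\label{main}
For every $\eta>0$ there is $\delta>0$ with the following property. Choose $r$ and then $d$ large enough, choose any $\gamma>0$, and then choose $M$ and $p$ large enough. Let $P$ be a $G$-invariant guess and let $T$ be a table. Let $\cO$ be a set of big views of measure at least $\eta$ on which $\val\ge\eta$. Then there is $c\in\B$ such that
$$\cO^*=\{S\in\cO:\dist_S(T(S),c)\le\gamma\}$$
has measure at least $\delta$.
\end{lemma}

The parameters $\epsilon,k$ of Theorem~\ref{hdx} are determined from $\eta$ in the proof. The next lemma upgrades closeness to equality on small views.

\begin{lemma}\label{exact}
Fix $r$, $M$ and a large $d$, and let $p$ be large. Let $T$ be a table, let $c\in\B$, and let $\psi_u$ be functions with $\sum_a\psi_u(a)^2\le1$. Then
$$\E\Big[\,|\psi_u(T(S)|_u)|\cdot\mathbf 1\big[\dist_S(T(S),c)\le\gamma_0,\ T(S)|_u\ne c|_u\big]\Big]\le\sqrt{3/r}.$$
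\end{lemma}

\subsection{Proofs of the theorems}
Take $\eta$ small, $\sqrt{3/r}\le\eta\delta$, and $\gamma=\min(\gamma_0,\eta/n^2)$. It is enough to prove the theorems with errors that tend to $0$ with $\eta$.

The coordinates of our codes are $G$-orbits of views, weighted by their probabilities. A random view is determined by two random elements $g,g'\in G$ and a bounded amount of further randomness. Its orbit depends only on $g^{-1}g'$ and that randomness. So the weights have a common denominator of size $O(|G|)$, and repeating coordinates gives an unweighted code of length $O(|G|)$. Each query reads an independent random copy of its coordinate. By Lemma~\ref{base} the rate is constant.

Let $c\in\B$ be nonzero. Then $c|_u\ne0$ with probability at least $1-\eta$, by Lemma~\ref{base} and sampling, since $M$ is large. Also $c|_\Gamma\neq0$ with probability at least $1-\eta$, since the fraction of nonzero symbols in $\Gamma$ has variance $O(1/n)$. These two facts give all the claims about distance and balance.

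\begin{proof}[Proof of Theorem~\ref{two}]
Encode $c\in\B$ by writing $c|_u$ for one representative of each orbit of small views, with total weight $1-\eta$. Likewise write $c|_S$ for the orbits of big views, with total weight $\eta$. A word makes a claim about any view: move the symbol of its representative to it by a random group element that maps one to the other. The test picks $(S,u)$. It accepts if the claim about $S$ lies in $\B_S$ and restricts to the claim about $u$.

Suppose $f$ is accepted with probability $\beta\ge2\eta$. Let $P_u$ be the distribution of its claim about $u$. This guess is invariant. Choose $T(S)$ to maximize $\val(S)$. Then $\E\val\ge\beta$, so $\cO=\{S:\val(S)\ge\beta-\eta\}$ has measure at least $\eta$. Take $c$ and $\cO^*$ from Lemma~\ref{main}. Lemma~\ref{exact} gives
$$\E[P_u(c|_u)\mid S\in\cO^*]\ge\beta-\eta-\sqrt{3/r}/\delta\ge\beta-2\eta .$$
By \eqref{hub}, removing the conditioning changes this by at most $\sqrt{2/(r\delta)}\le\eta$. So $\agr(f,C)\ge(1-\eta)(\beta-3\eta)\ge\beta-4\eta$.
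\end{proof}

In the binary codes, a coordinate is the orbit of a view together with a uniformly random linear functional. For a big view the functional is on $\B_S$. For a small view or a grid it is on all tuples of symbols, and it induces a functional on $\B_S$. A word $f$ defines a $[-1,1]$-valued function $f_u$ of the functional, the average of $(-1)^f$ over copies. Its Fourier coefficients $\hat f_u(a)$ are indexed by tuples of symbols. We define $f_\Gamma$ and $f_S$ in the same way. All these families are $G$-invariant.

\begin{proof}[Proof of Theorem~\ref{three}]
We may assume $\epsilon\le1/2$ and $\eta\le\epsilon^3/1000$. Let $J$ be a power of two with $4/\epsilon\le J<8/\epsilon$, and identify $\{0,\dots,J-1\}$ with $\F_2^{\log J}$. Put $\xi=\epsilon/16$. Small views of \emph{scale} $j$ have $M_j=M\lceil\xi^{-2}\rceil^j$ cells.

A message is a pair $(c,b)\in\B\times\F_2^{\log J}$. At the coordinate $(u,\varphi)$, where $u$ has a uniformly random scale $j$, write $\varphi(c|_u)+b\cdot j$. These coordinates have weight $1-\eta$. At the coordinate $(S,\psi,v)$, with $v\in\F_2^{\log J}$, write $\psi(c|_S)+b\cdot v$. Note that messages with $c=0$ and $b\neq0$ are exactly balanced. The test checks that
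$$f(u,\varphi)+f(S,\psi,v)+f(S,\psi+\varphi,v+j)=0 .$$

Let $R_j(S,\alpha)=\E[\hat f_u(\alpha|_u)\mid S]$, with $u$ of scale $j$. If $f$ is accepted with probability at least $1/2+\epsilon$, Fourier expansion gives
$$2\epsilon\le\E_S\sum_{\alpha,b}\hat f_S(\alpha,b)^2\,\E_j(-1)^{b\cdot j}R_j(S,\alpha)\le\E_S\max_{\alpha\in\B_S}\E_j|R_j(S,\alpha)| .$$
Let $T(S)$ attain the maximum. The maximum is at least $\epsilon$ on a set of measure at least $\epsilon$. So for some scale $j_0$, there is a subset $\cO$ of measure at least $\epsilon/J$ on which $|R_{j_0}(S,T(S))|\ge\epsilon$. Apply Lemma~\ref{main} at this scale, with $P_u=\hat f_u^2$, to get $c$ and $\cO^*$.

Fix $S\in\cO^*$, and put $\rho=\dist_S(T(S),c)$. If $M_j\rho\le\xi$, then $T(S)|_u=c|_u$ except with probability $\xi$. If $M_j\rho\ge1/\xi$, then $\rho$ is bounded below independently of $p$. By sampling, $T(S)|_u=c|_u$ then has probability at most $e^{-1/(2\xi)}+o(1)\le\xi$. At most one scale is in neither case. Hence
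$$\epsilon\le\frac1J+2\xi+\E_j|R_j(S,c)|+\E\big[|\hat f_u(T(S)|_u)|\cdot\mathbf 1[T(S)|_u\ne c|_u]\ \big|\ S\big].$$
Average this over $\cO^*$. The last term is at most $\eta$ by Lemma~\ref{exact}. By \eqref{hub}, $R_j(S,c)$ is on average within $\eta$ of $\chi_j=\E_SR_j(S,c)$. So $\E_j|\chi_j|\ge\epsilon/2$.

By Parseval's identity, some $b$ has $|\E_j(-1)^{b\cdot j}\chi_j|\ge\epsilon/(2\sqrt J)$. This is the correlation of $f$ with the encoding of $(c,b)$ on the small views. Thus $\cor(f,C)\ge\epsilon/(2\sqrt J)-2\eta\ge\epsilon^{3/2}/7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{many}]
Encode $c$ by the values of all linear functionals on $c|_\Gamma$, $c|_u$ and $c|_S$. Give the grids weight $1-\eta$, and the other two parts weight $\eta/2$ each. The test picks $H$. Then, independently given $H$, it picks $(u_i,\varphi_i)$, $(S_j,\psi_j)$ and $(\Gamma_{ij},\nu_{ij})$ for $i,j\in[m]$. It checks that
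$$f(\Gamma_{ij},\nu_{ij})+f(u_i,\varphi_i)+f(S_j,\psi_j)+f(S_j,\psi_j+\varphi_i+\nu_{ij})=0$$
for all $i,j$. The acceptance probability is the average, over all subsets of the $m^2$ checks, of the bias of their sum. So it suffices to show that for a nonempty subset, the absolute value $\beta$ of the bias is at most $\cor(f,C)+O(\sqrt\eta)$.

Pick a check $(i,j)$ in the subset and drop its indices. Fix all the randomness except $\varphi,\psi,\nu$ and $\Gamma$. The product of the signs of the checks has the form
$$f_\Gamma(\nu)\,A(\varphi)\,B(\psi)\,f_S(\psi+\varphi+\nu),\qquad |A|,|B|\le1 .$$
Neither $A$ nor $B$ depends on $\Gamma$, and $A$ is independent of $S$ given $u$. Put $Q(H,\alpha)=\E[\hat f_\Gamma(\alpha|_\Gamma)\mid H]$. The expectation of the product is $\sum_\alpha\hat f_S(\alpha)\hat B(\alpha)\hat A(\alpha|_u)Q(H,\alpha)$.

Let $P_u(a)=\E[\hat A(a)^2\mid u]$, which is an invariant guess. By Cauchy--Schwarz and Parseval,
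$$\beta^2\le\E_S\max_{\alpha\in\B_S}\E\big[P_u(\alpha|_u)\,Q(H,\alpha)^2\mid S\big].$$
We may assume $\beta^2\ge2\eta$. Let $T(S)$ attain the maximum, and let $\cO$ be the set where it is at least $\beta^2-\eta$. Lemma~\ref{main} gives $c$ and $\cO^*$. For $S\in\cO^*$, we have $T(S)|_\Gamma=c|_\Gamma$ except with probability $n^2\gamma\le\eta$. Therefore
$$\E[Q(H,c)^2\mid S\in\cO^*]\ge\beta^2-5\eta .$$
By sampling, $Q(H,c)$ is within $o(1)$ in $L^2$ of $\chi=\E\hat f_\Gamma(c|_\Gamma)$. So $\beta^2\le\chi^2+6\eta$. Finally, $\cor(f,C)\ge|\chi|-2\eta$.
\end{proof}

It remains to prove the three lemmas. Section~\ref{basesec} proves Lemma~\ref{base}. Section~\ref{gluesec} finds an assignment that roughly matches a table. Section~\ref{finalsec} corrects it and proves Lemmas~\ref{main} and~\ref{exact}.

\section{The base code is testable}\label{basesec}

Fix a cell $(x,y)$, and let $e,e'$ be edges at $x,y$. Call $E_e\times E_y$ a \emph{row block}, $E_x\times E_{e'}$ a \emph{column block}, and $E_e\times E_{e'}$ a \emph{square}. We weight them by choosing $e,e'$ at random.

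A nonzero word of $C_x$ is nonzero on a $\delta_0$ fraction of the wires at some clone. Hence it is nonzero on $E_e$ with probability at least $\delta_0$. So two distinct symbols differ on at least a $\delta_0$ fraction of the row blocks, and on at least a $\delta_0^2$ fraction of the squares.

\begin{lemma}\label{block}
Let $K=4/(\kappa_0\delta_0)$. Let $w_1,w_2$ be $E_x\times E_y$ matrices that differ on a $\Delta$ fraction of the squares. Suppose the rows of $w_1$ are in $C_y$ and the columns of $w_2$ are in $C_x$. Then some symbol $w$ differs from $w_1$ on at most a $K\Delta$ fraction of the row blocks, and from $w_2$ on at most a $K\Delta$ fraction of the column blocks.
\end{lemma}

\begin{proof}
We may assume $\Delta\le\kappa_0\delta_0/2$. The pairs of clones partition $E_x\times E_y$ into $D\times D$ submatrices. In each of them, $w_1$ and $w_2$ differ in at most a $\Delta$ fraction of entries. Apply Lemma~\ref{local} to each submatrix to define $w$.

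Suppose $w\neq w_1$ in a row of a submatrix. Then they differ in a $\delta_0$ fraction of its entries, while $w\ne w_2$ in at most a $\delta_0/2$ fraction. So $w_1\ne w_2$ on at least a $\delta_0/2$ fraction of the squares of the row block containing this row. By Markov's inequality, such blocks have measure at most $2\Delta/\delta_0$. Columns are symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{base}]
There are $2|E|/D$ clones, each with at most $D/8$ parity checks. An invariant matrix has $|E|^2/|G|$ free entries, and its rows and columns give at most $|E|^2/(2|G|)$ constraints up to symmetry. This gives the dimension bound.

Take a nonzero column of a codeword, and let $\mu$ be the measure of the points $x$ at which it is nonzero on $E_x$. Each such point has a $\delta_0$ fraction of such neighbors. So $\delta_0\mu\le\mu^2+\lambda_0\mu$, and $\mu\ge\delta_0/2$. For each such $x$, apply the same bound to a nonzero row indexed in $E_x$. This proves the first part.

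For the second part, put $\sigma=\delta_0/(16K)$ and $\rho=\viol(F)$. Call $(e,y)$ \emph{heavy} if $(e,y_1)$ is violated for more than a $\sigma$ fraction of the neighbors $y_1$ of $y$. Define heavy pairs $(x,e')$ symmetrically.

Since $F$ is invariant, $\P_y[(e,y)\text{ is violated}]$ depends only on the two types in $e$. It is therefore at most $n^2\rho\le\sigma/2$ for \emph{every} $e$. Apply the eigenvalue bound for each $e$ separately, and likewise in the other direction. The heavy pairs then have total measure at most $4\lambda_0^2\rho/\sigma^2$.

Call a cell \emph{bad} if more than a $\sigma$ fraction of its pairs in either direction are heavy. Bad cells have measure at most $4\lambda_0^2\rho/\sigma^3$.

Let $z=(x,y)$ be a cell that is not bad. On the row block of $e=\{x,x_1\}$, copy $w_1$ from $F(x_1,y)$. On the column block of $e'=\{y,y_1\}$, copy $w_2$ from $F(x,y_1)$. The two agree on the square $(e,e')$ unless $(e,y_1)$ or $(x_1,e')$ is violated. So $\Delta\le4\sigma$.

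Let $F'(z)$ be the symbol from Lemma~\ref{block}. It differs from $w_1$ and $w_2$ on at most a $\delta_0/4$ fraction of the respective blocks, and this determines it uniquely. On bad cells put $F'=F$. By uniqueness, $F'$ is invariant.

Suppose $(e,y)$ is not heavy, and neither $(x,y)$ nor $(x_1,y)$ is bad. For all but a $\delta_0/2+\sigma<\delta_0$ fraction of the edges $e'=\{y,y_1\}$, the symbols
$$F'(x,y),\quad F(x,y_1),\quad F(x_1,y_1),\quad F'(x_1,y)$$
agree on the square $(e,e')$. By the distance of $C_y$, $F'$ does not violate $(e,y)$. The other direction is the same. Hence $\viol(F')\le20\lambda_0^2\rho/\sigma^3\le\rho/2$ when $\lambda_0$ is small.

If $F'(z)\ne F(z)$, then $F(z)$ differs from $w_1$ on at least a $\delta_0/2$ fraction of the row blocks, and these are violated pairs. So $\dist(F,F')\le2\rho/\delta_0$. Iterating, we reach a codeword within distance $4\rho/\delta_0$.
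\end{proof}

\section{From local agreement to one assignment}\label{gluesec}

We start with two lemmas about a single copy of $X$. In the first, $o_1$ and $o_2$ are independent random centers given the random point $x$.

\begin{lemma}[gluing]\label{glue}
Let $\cO$ be a set of centers of measure $\mu$, bounded below independently of $p$. For $o\in\cO$, let $\varphi_o$ map the points of $o$ to a space with a metric $\varrho\le1$. Suppose that
$$\E\big[\mathbf 1[o_1,o_2\in\cO]\,\varrho(\varphi_{o_1}(x),\varphi_{o_2}(x))\big]\le\zeta\mu^2 .$$
Then some $\varphi$ on $V$ has $\E[\varrho(\varphi_o(x),\varphi(x))\mid o\in\cO]\le\zeta+o(1)$.
\end{lemma}

\begin{proof}
For each $x$, put $\varphi(x)=\varphi_{o_2}(x)$ for the best choice of $o_2\in\cO$. It does at least as well as a random choice. By sampling, $\P[o_2\in\cO\mid x]$ is within $o(1)$ of $\mu$ in $L^2$, and the bound follows.
\end{proof}

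\begin{lemma}\label{oned}
For all $\eta',\gamma'\in(0,1)$ there is $\delta_1>0$ such that the following holds when $r,d,p$ are large, in this order. For $o\in\cO$ let $t_o$ be a function on the points of $o$. For each hub let $\pi_h$ be a random function on its points, sampled independently of everything else. If
$$\P[o\in\cO\text{ and }t_o|_\tau=\pi_h|_\tau]\ge\eta',$$
then some $f$ on $V$ has $\P[o\in\cO\text{ and }\dist_o(t_o,f)\le\gamma']\ge\delta_1$.
\end{lemma}

\begin{proof}
Let $A$ be a random $k$-subset of $\omega$, and put $\zeta=\eta'^2/32$. For $A\subset\tau$, let $q_A(a)=\P[o\in\cO,\ t_o|_A=a\mid A]$, and call $a$ \emph{popular} if $q_A(a)\ge\zeta$. Let $q_{A,h}(a)$ be the same probability conditioned also on $h$.

Given $A$, the probability that $o\in\cO$ and that $t_o|_A=\pi_h|_A$ is an unpopular string is at most
$$\Big(\sum_{a\text{ unpopular}}\E_h\,q_{A,h}(a)^2\Big)^{1/2}\le(\zeta+2/r)^{1/2}\le\eta'/4,$$
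by Cauchy--Schwarz and \eqref{hub}. Also $\P[A\not\subset\tau]\le kr/d\le\eta'/4$. So with probability at least $\eta'/2$ we have $A\subset\tau$, $o\in\cO$, and $t_o|_A$ is popular.

For each $A$, independently, let $F[A]$ be a random popular string. There are at most $1/\zeta$ of them. If there is none, or if $A$ contains a center, fill $F[A]$ with a new dummy symbol that names the set of types of $A$.

In the direct product test, $A$ and $A'$ are independent and identically distributed given $\omega$, $o$ and $B$. So with probability at least $\eta'^2/4$, both $t_o|_A$ and $t_o|_{A'}$ are popular. Hence some choice of $F$ passes with probability at least $\zeta^2\eta'^2/4$.

Apply Theorem~\ref{hdx}(c) with $\epsilon=\min(\zeta^2\eta'^2/4,\gamma'/2)$, and let $f$ and $\delta'$ be the resulting function and probability. Given a vertex of $A$, the set of types of $A$ is uniform among $\binom{d-1}{k-1}$ possibilities. So dummy faces contribute at most $2/\binom{d-1}{k-1}\le\delta'/2$. By popularity, with probability at least $\zeta\delta'/2$ we have $A\subset\tau$, $o\in\cO$, and $t_o$ differs from $f$ on at most a $\gamma'/2$ fraction of $A$.

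By \eqref{cheb}, centers with $\dist_o(t_o,f)>\gamma'$ contribute at most $8/(k\gamma'^2)$. This is at most $\zeta\delta'/4$ for large $k$. Take $\delta_1=\zeta\delta'/4$. Any dummy values of $f$ can be replaced arbitrarily.
\end{proof}

Now fix $\eta$, $P$ and $T$ as in Lemma~\ref{main}, and call $S$ \emph{good} if $\val(S)\ge\eta$. The constants $\delta_2,\dots,\delta_5$ below depend only on $\eta$. Let $\theta\le1/(2n^2)$ be a parameter, to be chosen after $d$ and before $M$.

Let $\cA(H)$ be the set of assignments $a$ to the cells of $H$ with $\E[P_u(a|_u)\mid H]\ge\eta/2$. This family is $G$-invariant. Let $\cL(H)\subset\cA(H)$ be a maximal subset whose members have pairwise $\dist_H>\theta$.

Suppose $\cL(H)$ had $m=\lceil4/\eta\rceil$ members. Their restrictions to $u$ are distinct except with probability $m^2e^{-\theta M}$. So $2\le m\eta/2\le1+m^3e^{-\theta M}$, which is false for large $M$. Thus $|\cL(H)|\le4/\eta$. For a good $S$, we have $T(S)\in\cA(H)$ with probability at least $\eta/2$ over $H$. Hence
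\begin{equation}\label{list}
\P\big[\dist_H(T(S),a)\le\theta\text{ for some }a\in\cL(H)\ \big|\ S\big]\ge\eta/2 .
\end{equation}

Put $\gamma_1=\gamma_0/12$. The next lemma decodes in one direction. It also holds with the two directions exchanged.

\begin{lemma}\label{row}
Fix $o'$, and let $\cO$ be a set of centers of measure at least $\eta/4$ such that $(o,o')$ is good for all $o\in\cO$. Then there is an assignment $F$ such that $\dist_{(o,o')}(T(o,o'),F)\le\gamma_1$ for a set of $o\in\cO$ of measure at least $\delta_2$.
\end{lemma}

\begin{proof}
Choose $(h',\tau')$ at random given $o'$. Let $t_o(x)$ be the restriction of $T(o,o')$ to $\{x\}\times\tau'$. Let $\pi_h$ be obtained in the same way from a random member of $\cL(h,h')$, or arbitrarily if there is none. By \eqref{list} and $n^2\theta\le1/2$,
$$\P[o\in\cO,\ t_o|_\tau=\pi_h|_\tau]\ge\frac\eta4\cdot\frac\eta2\cdot\frac\eta4\cdot\frac12=:2\eta' .$$
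So this probability is at least $\eta'$ for at least an $\eta'$ fraction of the $(h',\tau')$. Put $\gamma'=\gamma_1/10$, and let $\delta_1$ be given by Lemma~\ref{oned}.

Let $\varphi_o(x)$ be the whole row $T(o,o')(x,\cdot)$, and compare rows by $\dist_{o'}$. Call $(x,o_1,o_2)$ \emph{deceptive} if $\varphi_{o_1}(x)$ and $\varphi_{o_2}(x)$ are more than $\gamma'$ apart, but agree on $\tau'$. By \eqref{cheb}, the expected measure of deceptive triples is at most $2/(n\gamma'^2)$. Since $n$ is large, we can fix $(h',\tau')$ so that Lemma~\ref{oned} applies and this measure is at most $\gamma'\delta_1^2$.

We obtain $f$ and a set $\cO_1\subset\cO$ of measure $\mu\ge\delta_1$ on which $\dist_o(t_o,f)\le\gamma'$. Two rows $\varphi_{o_1}(x),\varphi_{o_2}(x)$ are $\gamma'$-close unless the triple is deceptive, or one of $t_{o_1}(x),t_{o_2}(x)$ differs from $f(x)$. By sampling, the hypothesis of Lemma~\ref{glue} holds for $\cO_1$ with $\zeta=4\gamma'+o(1)$.

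So some $F$ has average distance at most $5\gamma'$ from $T(o,o')$ over $\cO_1$. By Markov's inequality, we can take $\delta_2=\delta_1/2$.
\end{proof}

\begin{lemma}\label{product}
Let $\cO$ be a set of good big views of measure at least $\eta$. Then there is an assignment $F$ such that $\dist_S(T(S),F)\le\gamma_0$ for a set of $S\in\cO$ of measure at least $\delta_3$.
\end{lemma}

\begin{proof}
For each $o'$, apply Lemma~\ref{row} repeatedly to $\{o:(o,o')\in\cO\}$. Remove the resulting set each time, until less than $\eta/4$ remains. This gives at most $1/\delta_2$ assignments $F_{o',a}$. Each is $\gamma_1$-close to $T(o,o')$ on its own \emph{cluster} of centers $o$, of measure at least $\delta_2$. The pairs $(o,o')$ covered by clusters have measure at least $3\eta/4$.

Let $y$ be a random point, and let $o_1',o_2'$ be independent given $y$. For a center $o_0$, consider the distance between the columns $F_{o_1',a}(\cdot,y)$ and $F_{o_2',b}(\cdot,y)$, measured once on $V$ and once by $\dist_{o_0}$. Let $\err(o_0)$ be the expectation of the absolute difference of the two, summed over $a$ and $b$. By sampling, $\E\err(o_0)=o(1)$. So we can fix $o_0$ such that $\err(o_0)=o(1)$ and $(o_0,o')$ is covered for at least an $\eta/4$ fraction of the $o'$.

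Apply Lemma~\ref{row} in the other direction to these $o'$. We get a set $\cO'$ of them, of measure at least $\delta_2$, and an assignment $F'$ that is $\gamma_1$-close to $T(o_0,o')$ for all $o'\in\cO'$. For $o'\in\cO'$, let $F_{o'}$ be the assignment $F_{o',a}$ whose cluster contains $o_0$. Then $\dist_{(o_0,o')}(F_{o'},F')\le2\gamma_1$.

By the triangle inequality and sampling, the maps $y\mapsto F_{o'}(\cdot,y)$ satisfy the hypothesis of Lemma~\ref{glue} on $\cO'$, with the metric $\dist_{o_0}$ and $\zeta=4\gamma_1+o(1)$. Since $\err(o_0)=o(1)$, the same holds with the distance on all of $V$.

We get an assignment $F$ such that, for at least half of $\cO'$, the probability that $F(z)\ne F_{o'}(z)$ given $o'$ is at most $10\gamma_1$. For such $o'$, sampling gives $\dist_{(o,o')}(F,F_{o'})\le11\gamma_1$ for all but $o(1)$ of the centers $o$. For those in the cluster of $F_{o'}$, the distance from $T(o,o')$ to $F$ is at most $12\gamma_1=\gamma_0$. Take $\delta_3=\delta_2^2/3$.
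\end{proof}

\section{From an assignment to a codeword}\label{finalsec}

In this section $S_1,S_2$ and $z$ are independent given $H$. Call $S_1,S_2$ \emph{disjoint} if they have different centers in both coordinates. This fails with probability at most $2/r$.

\begin{lemma}\label{popular}
For every assignment $F$ there is an assignment $F^*$, equal to $F$ if $F$ is a codeword, such that for every table $T$,
$$\P\big[S_1,S_2\text{ disjoint},\ \dist_{S_1}(T(S_1),F)\le\gamma_0,\ T(S_1)(z)=T(S_2)(z)\ne F^*(z)\big]=o(1).$$
\end{lemma}

\begin{proof}
Choose a random square at $z=(x,y)$, with edges $\{x,x_1\}$ and $\{y,y_1\}$, and put $\bar z=(x_1,y_1)$. For a symbol $a$, let $\Delta(z,a)$ be the probability that $a$ and $F(\bar z)$ differ on this square. Let $F^*(z)$ minimize $\Delta(z,\cdot)$. Distinct symbols differ on a $\delta_0^2=8\gamma_0$ fraction of the squares. So $\Delta(z,a)<4\gamma_0$ implies $a=F^*(z)$. In particular, $F^*=F$ for a codeword.

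Fix the types of $z$ and of two disjoint views $S_1,S_2$. There are boundedly many choices. Let $\Delta_{S_1}(z,a)$ be defined like $\Delta(z,a)$, but with the square drawn from chambers that also contain the centers of $S_1$.

Suppose $\dist_{S_1}(T(S_1),F)\le\gamma_0$. Given $S_1$, the probability that $T(S_1)(\bar z)\ne F(\bar z)$ is at most $(n/(n-1))^2\gamma_0\le2\gamma_0$. Moreover, $T(S_1)(z)$ and $T(S_1)(\bar z)$ agree on the square, because $T(S_1)$ is the restriction of a codeword. Since $z$ and $\bar z$ are $\lambda$-independent given $S_1$,
\begin{equation}\label{near}
\Delta_{S_1}(z,T(S_1)(z))\le\tfrac52\gamma_0
\end{equation}
for all but $o(1)$ of the cells $z$.

Now fix $z$, and let $p_i(a)=\P[T(S_i)(z)=a\mid z]$. The views $S_1,S_2$ are $\lambda$-independent given $z$. So the probability that both claim the same symbol $a$, with $p_2(a)<\lambda$, is at most
$$\sum_{a:\,p_2(a)<\lambda}\Big(p_1(a)p_2(a)+\lambda\sqrt{p_1(a)p_2(a)}\Big)\le2\lambda .$$
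There are at most $1/\lambda$ other symbols. For each of them, sampling gives $|\Delta_{S_1}(z,a)-\Delta(z,a)|\le\gamma_0/2$ except with probability $O(\lambda^2)$ over $S_1$.

So, outside an event of probability $o(1)$, \eqref{near} shows that the common symbol $a$ has $\Delta(z,a)\le3\gamma_0$. Hence it equals $F^*(z)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{exact}]
Let $q_u(a)$ be the probability, given $u$, that $\dist_S(T(S),c)\le\gamma_0$ and $T(S)|_u=a$. By Cauchy--Schwarz, the square of the expectation to be bounded is at most $\E\sum_{a\ne c|_u}q_u(a)^2$. This is the probability that $T(S_1)$ and $T(S_2)$ are both $\gamma_0$-close to $c$, and that $T(S_1)|_u=T(S_2)|_u\ne c|_u$. Apply Lemma~\ref{popular} with $F=c$ to each of the $M$ cells of $u$. The probability is at most $2/r+M\cdot o(1)\le3/r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{main}]
Lemma~\ref{product} gives an assignment $F$ and a set $\cO_1\subset\cO$ of measure at least $\delta_3$ on which $\dist_S(T(S),F)\le\gamma_0$. Let $F^*$ be given by Lemma~\ref{popular}.

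\emph{Reducing the error.} By \eqref{list} and Cauchy--Schwarz, with probability at least
$$(\delta_3\eta/2)^2\cdot\eta/4=:4\delta_4,$$
both $S_1$ and $S_2$ lie in $\cO_1$, and $T(S_1),T(S_2)$ are $\theta$-close on $H$ to the same member of $\cL(H)$. Take $2/r\le\delta_4$, so that they are also disjoint with probability at least $3\delta_4$.

In this event $\dist_H(T(S_1),T(S_2))\le2\theta$. By Lemma~\ref{popular} and Markov's inequality, $\dist_H(T(S_1),F^*)\le3\theta$ except with probability $o(1)$. By sampling, $\dist_{S_1}(T(S_1),F^*)\le4\theta$ except with probability $o(1)$. So both of the sets
\begin{align*}
\cO_2&=\{S\in\cO:\dist_S(T(S),F^*)\le4\theta\},\\
W&=\{H:\dist_H(F^*,a)\le4\theta\text{ for some }a\in\cA(H)\}
\end{align*}
have measure at least $2\delta_4$.

The restriction $T(S)$ violates nothing. So for $S\in\cO_2$, the assignment $F^*$ violates at most an $8\theta$ fraction of the pairs in each direction, conditioned on $S$. By sampling, $\viol(F^*)\le17\theta$.

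\emph{Making the assignment invariant.} Let $g\in G$ and $H\in gW$. Since $\cA$ is invariant, $gF^*$ is $5\theta$-close on $H$ to a member of $\cL(H)$. Choose $g_1,g_2$ and $H$ independently. By Cauchy--Schwarz, $g_1F^*$ and $g_2F^*$ are $5\theta$-close on $H$ to the same member with probability at least $(2\delta_4)^2\eta/4=:2\delta_5$. By sampling, the set
$$Q=\{g\in G:\dist(F^*,gF^*)\le11\theta\}$$
has density at least $\delta_5$.

The subgroup generated by $Q$ has index at most $1/\delta_5<p$. An element of order $p$ acts trivially on fewer than $p$ cosets. Such elements generate $G$, so this subgroup is all of $G$.

The set $Q$ is symmetric and contains the identity. Along a shortest path in its Cayley graph, every third vertex has a neighborhood disjoint from the others. So every element of $G$ is a product of at most $3/\delta_5$ elements of $Q$. Hence $\dist(F^*,gF^*)\le33\theta/\delta_5$ for all $g$.

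Let $F^\circ(z)$ be the value that $(gF^*)(z)$ takes for more than half of the $g\in G$, or $0$ if there is no such value. Then $F^\circ$ is invariant, and $\dist(F^*,F^\circ)\le66\theta/\delta_5$. Consequently $\viol(F^\circ)=O(\theta/\delta_5)$.

\emph{Decoding.} Choose $\theta$ small in terms of $\delta_5$, $n$ and $\gamma$. Then Lemma~\ref{base} applies to $F^\circ$, and gives $c\in\B$ with $\dist(F^*,c)=O(\theta/\delta_5)$. By sampling, all but $o(1)$ of the views in $\cO_2$ satisfy
$$\dist_S(T(S),c)=O(\theta/\delta_5)\le\gamma .$$
The lemma follows with $\delta=\delta_4$, which depends only on $\eta$.
\end{proof}

\end{document}
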